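\documentclass[reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}

\title[The optimal constant in Schoen's inequality]{The optimal constant in Schoen's eigenvalue inequality for three-manifolds with a scalar or Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Schoen proved that the first nonzero Laplace eigenvalue of a closed manifold of pinched negative curvature and dimension at least three is bounded below by a constant times the inverse square of the volume. We show that in dimension three the lower bound on sectional curvature can be replaced by a lower bound on scalar curvature, and we determine the optimal constant for large volume. It is $16\pi^4/9$ if the scalar curvature is at least $-6$, and $4\pi^4$ if the Ricci curvature is at least $-2$. In particular, an orientable hyperbolic three-manifold of finite volume $V$ satisfies $\lambda_1\ge(1+V/2\pi^2)^{-2}$. We also find the optimal constants for the Cheeger constant and give an explicit form of the Burger--Canary inequality. The lower bounds come from an isoperimetric inequality whose proof does not use the Margulis lemma. The examples showing optimality are negatively curved metrics built from Weil--Petersson geodesics.
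\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of volume $V$, and let $\widetilde M$ be its universal cover. We write $\lambda_1(M)$ for the first nonzero eigenvalue of the Laplacian, and
\[
h(M)=\inf_{\Omega\subset M}\frac{|\partial\Omega|}{\min\{|\Omega|,V-|\Omega|\}},\qquad
h(\widetilde M)=\inf_{\Omega\Subset\widetilde M}\frac{|\partial\Omega|}{|\Omega|}
\]
for the Cheeger constants. Here $|\cdot|$ denotes volume or area. This paper is concerned with how small $\lambda_1(M)$ and $h(M)$ can be, in terms of $V$, when $M$ is a three-manifold that admits negative curvature.

On hyperbolic surfaces of a given area, $\lambda_1$ can be arbitrarily small \cite{SWY80}. Schoen \cite{Sch82} discovered that this does not happen in higher dimensions. If $M$ has dimension $n\ge3$ and sectional curvature $-1\le K\le-\kappa^2<0$, then
\begin{equation}\label{eq:schoen}
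\lambda_1(M)\ge\min\Big\{\frac{(n-1)^2\kappa^2}{4},\frac{\delta_n}{V^2}\Big\}
\end{equation}
for a constant $\delta_n>0$. Dodziuk and Randol \cite{DR86} gave another proof, which covers hyperbolic manifolds of finite volume. Burger and Canary \cite{BC94} obtained a version for geometrically finite manifolds, and Hamenst\"adt \cite{Ham19} compared the small eigenvalues with those of the thick part. Cyclic covers show that the power of $V$ in \eqref{eq:schoen} is correct. See \cite{Whi13,BGH20} for other families of three-manifolds with this behaviour.

The constant is another matter. These arguments rest on the Margulis lemma, and the explicit value recorded in \cite{FKP10} for hyperbolic three-manifolds is $\pi^2/2^{50}$. To our knowledge, the optimal constant was not known in any dimension or for any normalisation of the curvature. The closest results with good constants compare the $L^2$ norm of a harmonic one-form with its Thurston norm \cite{KM97,BD17,Ste22}. They bear on $\lambda_1$ along the cyclic covers of a fixed manifold.

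We determine the optimal constant in dimension three, when the metric is normalised by its scalar curvature or by its Ricci curvature. Throughout the paper we assume one of the following two bounds, and define $A$ accordingly:
\begin{equation}\label{eq:A}
A:=\begin{cases}
4\pi/3&\text{under the assumption }\scal\ge-6,\\
2\pi&\text{under the assumption }\Ric\ge-2.
\end{cases}
\end{equation}

\begin{theorem}\label{thm:main}
Let $M$ be a closed orientable three-manifold which admits a metric of negative sectional curvature. Let $g$ be any metric on $M$ satisfying one of the bounds in \eqref{eq:A}, and let $0<\kappa\le1$ be such that $h(\widetilde M)\ge2\kappa$. Then
\[
\frac1{\sqrt{\lambda_1(M)}}\le\frac1\kappa+\frac{V}{\pi A}
\qquad\text{and}\qquad
\frac1{h(M)}\le\frac1{2\kappa}+\frac{V}{2A}.
\]
\end{theorem}

No bound on the sectional curvature of $g$ is assumed. A number $\kappa$ as in the statement always exists, because $\pi_1(M)$ is not amenable \cite{Bro81}. If $K\le-\kappa^2$, then $h(\widetilde M)\ge2\kappa$ by \cite{Yau75}. Hence the theorem applies, with $A=2\pi$, to all the orientable three-manifolds in \eqref{eq:schoen}. Under a scalar curvature bound some dependence on $\kappa$ is unavoidable, as one sees by attaching a round sphere through a thin Gromov--Lawson neck \cite{GL80}.

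The coefficients of $V$ cannot be decreased, even if $g$ is negatively curved and the terms in $\kappa$ are replaced by arbitrary functions of $\kappa$.

\begin{theorem}\label{thm:sharp}
Fix one of the bounds in \eqref{eq:A} and let $\eta>0$. There is a closed orientable three-manifold of negative sectional curvature which satisfies this bound and has, for each $k\ge1$, a Riemannian cover $M_k$ of degree $k$ with
\[
\lambda_1(M_k)\,|M_k|^2\le\pi^2A^2+\eta
\qquad\text{and}\qquad
h(M_k)\,|M_k|\le2A+\eta .
\]
\end{theorem}

To combine the two statements, let $c(\kappa)$ be the lower limit of $\lambda_1V^2$ as $V\to\infty$, taken over the closed orientable three-manifolds which satisfy $K\le-\kappa^2$ and the chosen normalisation. Then
\[
\inf_{\kappa>0}c(\kappa)=\lim_{\kappa\to0}c(\kappa)=
\begin{cases}
16\pi^4/9&\text{for }\scal\ge-6,\\
4\pi^4&\text{for }\Ric\ge-2.
\end{cases}
\]
The corresponding constants for $hV$ are $8\pi/3$ and $4\pi$.

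Two special cases concern hyperbolic manifolds. When $M$ has cusps, $\lambda_1(M)$ denotes the bottom of the spectrum on the orthogonal complement of the constants.

\begin{corollary}\label{cor:hyp}
Every complete orientable hyperbolic three-manifold of finite volume $V$ satisfies
\[
\lambda_1(M)\ge\frac{4\pi^4}{(V+2\pi^2)^2}.
\]
If it is closed, it also satisfies $h(M)\ge4\pi/(V+2\pi)$.
\end{corollary}

In infinite volume, Burger and Canary \cite{BC94} bound the bottom of the spectrum $\lambda_0$ from below by a constant times $W^{-2}$, where $W$ is the volume of the $1$-neighbourhood of the convex core. In the convex cocompact case we obtain the constant $\pi^4$ for large $W$.

\begin{theorem}\label{thm:cc}
Let $N$ be an orientable, nonelementary, convex cocompact hyperbolic three-manifold of infinite volume. Then
\[
\lambda_0(N)\ge\Big(\frac2{\sqrt3}+\frac{\sqrt W}{\pi}\Big)^{-4}.
\]
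\end{theorem}

If the limit set has Hausdorff dimension $\delta\ge1$, then $\lambda_0(N)=\delta(2-\delta)$ by \cite{Sul87}. Thus $2-\delta$ is at least half of the right-hand side.

We do not determine the optimal constants within the narrower classes defined by sectional curvature. For the normalisation $K\ge-1$, our results place $\inf_\kappa c(\kappa)$ between $4\pi^4$ and $16\pi^4$. For closed orientable hyperbolic manifolds, they place the lower limit of $hV$ between $4\pi$ and $8\pi$. See Remark \ref{rem:sectional}.

The proof of Theorem \ref{thm:main} treats a separating surface according to its genus. Spheres and tori cut off pieces whose fundamental group has cyclic image, and such pieces inherit the isoperimetric inequality of $\widetilde M$. This use of amenability goes back to Brooks \cite{Bro81} and is also a step in the work of Otal and Rosas \cite{OR09} on surfaces. A component of genus at least two is handled by the second variation argument of Schoen and Yau \cite{SY79}. The number $A$ is the known lower bound for the area of a two-sided stable minimal surface of genus two. For scalar curvature see \cite{SZ97}; in hyperbolic manifolds the bound is due to Uhlenbeck, see \cite{BD17}. We apply this argument to a minimiser of area minus a function of the enclosed volume. This is a form of the isoperimetric profile comparison of Bavard--Pansu \cite{BP86} and Bray \cite{Bra97}.

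For Theorem \ref{thm:sharp} we need arbitrarily long necks which are almost products with a surface of genus two, and whose curvature is uniformly negative. We obtain them by moving slowly along a Weil--Petersson geodesic and correcting the length of the transverse direction. The correction is the function that appears in the formulae of Wolpert \cite{Wpt86} and Wolf \cite{Wol12} for second variations on Teichm\"uller space.

Section \ref{sec:prelim} collects what we need on surfaces in three-manifolds, rearrangement and Weil--Petersson geodesics. In Section \ref{sec:proof} we prove a topological lemma, the isoperimetric inequality and Theorem \ref{thm:main}. We then construct the examples, and finish with noncompact manifolds.

\section{Preliminaries}\label{sec:prelim}

Three-manifolds are connected and orientable. A \emph{domain} is a compact submanifold of codimension zero with smooth boundary, and need not be connected.

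\subsection*{Isoperimetric regions}
We use the compactness theorem for sets of finite perimeter and the following regularity theorem, see \cite{Mor03}. If a bounded set in a Riemannian three-manifold minimises perimeter among bounded sets of the same volume, then up to a null set it is a domain whose boundary has constant mean curvature.

Let $\Sigma$ be a boundary component of a domain. Denote its area by $a$, its outer unit normal by $\nu$ and its second fundamental form by $\II$, and suppose that $H=\tr\II$ is constant. Move $\Sigma$ a distance $t$ in the direction $\nu$, keeping the other components fixed. The volume $v_t$ and the boundary area $p_t$ of the resulting domain satisfy, at $t=0$,
\begin{equation}\label{eq:variation}
v'=a,\qquad v''=p'=Ha,\qquad p''=H^2a-\int_\Sigma\big(\Ric(\nu,\nu)+|\II|^2\big).
\end{equation}

Put $m=3$ in the first case of \eqref{eq:A} and $m=4$ in the second. The curvature assumption is used only through the next lemma.

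\begin{lemma}\label{lem:gauss}
If $\Sigma$ has genus at least two, then
\[
\int_\Sigma\big(\Ric(\nu,\nu)+|\II|^2\big)\ge m(A-a).
\]
\end{lemma}

\begin{proof}
Let $K_\Sigma$ be the Gaussian curvature of $\Sigma$, and let $e_1,e_2$ be an orthonormal tangent frame. The Gauss equation gives
\begin{align*}
\Ric(\nu,\nu)+|\II|^2&=\tfrac12\big(\scal+|\II|^2+H^2\big)-K_\Sigma\\
&=\Ric(e_1,e_1)+\Ric(e_2,e_2)+H^2-2K_\Sigma .
\end{align*}
By the Gauss--Bonnet theorem, $\int_\Sigma K_\Sigma\le-4\pi$. The first line yields the lower bound $4\pi-3a$ when $\scal\ge-6$. The second yields $8\pi-4a$ when $\Ric\ge-2$.
\end{proof}

\subsection*{Rearrangement}
We pass from isoperimetric inequalities to eigenvalues by the classical rearrangement argument, in the following form. Norms are $L^2$ norms, and $u_+=\max\{u,0\}$.

\begin{lemma}\label{lem:rearr}
Let $u$ be a smooth function such that $\{u\ge0\}$ is compact and contains finitely many critical points. Let $\alpha,\beta,L>0$. Suppose that for every regular value $t\in(0,\max u)$ we have
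\[
\frac1{|\{u=t\}|}\le\alpha\,\mathbf 1_{\{v\le L\}}+\frac\beta v,\qquad\text{where }v=|\{u>t\}|.
\]
Then $\|u_+\|\le\big(2\alpha L/\pi+2\beta\big)\|\nabla u_+\|$.
\end{lemma}

\begin{proof}
The function $\mu(t)=|\{u>t\}|$ is continuous and strictly decreasing on $[0,\max u]$. Away from finitely many values it is smooth, with $-\mu'(t)=\int_{\{u=t\}}|\nabla u|^{-1}$. Let $f$ be its inverse, and put $y(v)=|f'(v)|\,|\{u=f(v)\}|$. Extend $f$ and $y$ by zero to $(0,\infty)$. Then $\|f\|=\|u_+\|$. By the coarea formula and the Cauchy--Schwarz inequality,
\[
\|\nabla u_+\|^2\ge\int_0^{\max u}\frac{|\{u=t\}|^2}{-\mu'(t)}\dd t=\|y\|^2 .
\]
The hypothesis gives
\[
f(v)=\int_v^\infty|f'(s)|\dd s\le\alpha\,\mathbf 1_{\{v\le L\}}\int_v^Ly(s)\dd s+\beta\int_v^\infty\frac{y(s)}s\dd s .
\]
The first term has norm at most $(2\alpha L/\pi)\|y\|$, by Wirtinger's inequality for functions on $[0,L]$ that vanish at $L$. The second has norm at most $2\beta\|y\|$, by the dual form of Hardy's inequality.
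\end{proof}

\subsection*{Weil--Petersson geodesics}
Let $S$ be a closed orientable surface of genus at least two. As in \cite{Tro92}, we regard its Teichm\"uller space as the space of metrics of curvature $-1$ modulo diffeomorphisms isotopic to the identity. A symmetric tensor is called \emph{transverse traceless} if its trace and its divergence vanish. The covariant derivative of such a tensor is totally symmetric. The tangent space to the hyperbolic metrics is the $L^2$-orthogonal sum of the transverse traceless tensors and the Lie derivatives of the metric. Up to a constant factor, the Weil--Petersson norm is the $L^2$ norm of the first component. All mapping classes, including those that reverse orientation, act by isometries.

A path of hyperbolic metrics $g_t$ is \emph{horizontal} if the endomorphism
\[
B=B_t:=\tfrac12\,g_t^{-1}\dot g_t
\]
is transverse traceless for all $t$. A smooth path in Teichm\"uller space has a unique horizontal lift through a given representative of one of its points. In the next lemma $\nabla^2$ is the Hessian of $g_t$, viewed as an endomorphism, and $\Delta=\tr\nabla^2$.

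\begin{lemma}\label{lem:wp}
Let $g_t$ be a horizontal lift of a nonconstant Weil--Petersson geodesic. For each $t$, let $w=w_t$ be the solution of $2w-\Delta w=|B|^2$ on $(S,g_t)$. Then $w>0$ and
\[
\dot B+B^2+\nabla^2w=w\,\Id .
\]
\end{lemma}

\begin{proof}
Positivity follows from the strong maximum principle, since $B\not\equiv0$. The endomorphism $\dot B$ is trace-free. It is symmetric because $g\dot B=\frac12\ddot g-2gB^2$.

We first show that $\dot B$ is orthogonal to the transverse traceless tensors. For any path of hyperbolic metrics, $\int\!\!\int_S\tr B^2$ is at least the suitably normalised Weil--Petersson energy of its projection, with equality for horizontal paths. So on short intervals $g_t$ minimises this integral among paths of hyperbolic metrics with the same endpoints. Consider a variation $\delta g=2gQ$, where $Q_t$ is transverse traceless and supported in such an interval. The area form does not depend on $t$ and is unchanged to first order. Moreover $\delta B=\dot Q+2[B,Q]$. Hence
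\[
0=\int\!\!\int_S\tr(B\dot Q)=-\int\!\!\int_S\tr(\dot BQ),
\]
which proves the orthogonality.

Next we compute the divergence of $\dot B$. As $\nabla B$ is totally symmetric, the Christoffel symbols satisfy $\dot\Gamma^k_{ij}=\nabla_jB^k_i$, and in particular $\dot\Gamma^i_{ik}=0$. Differentiating $\nabla_iB^i_j=0$ in $t$ gives
\[
\nabla_i\dot B^i_j=\dot\Gamma^k_{ij}B^i_k=\tfrac12\,\partial_j|B|^2 .
\]
Since the curvature is $-1$, the tensor $E=\nabla^2w-\frac12(\Delta w)\Id$ satisfies
\[
\dv E=\tfrac12\,\mathrm d(\Delta w-2w)=-\tfrac12\,\mathrm d|B|^2 .
\]
Therefore $\dot B+E$ is transverse traceless. Integration by parts shows that $E$ is also orthogonal to all transverse traceless tensors, so $\dot B+E=0$. Finally $B^2=\frac12|B|^2\Id$, and thus
\[
\dot B+B^2+\nabla^2w=\tfrac12\big(|B|^2+\Delta w\big)\Id=w\,\Id .\qedhere
\]
\end{proof}

We also use two results on pseudo-Anosov mapping classes.
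\begin{itemize}
\item[(a)] A pseudo-Anosov class preserves a unique complete Weil--Petersson geodesic in Teichm\"uller space, its \emph{axis}, and acts on it by a nontrivial translation \cite{DW03}.
\item[(b)] If two pseudo-Anosov classes $\psi,\psi'$ have no common fixed point in the space $\mathcal{PML}$ of projective measured laminations, then $\psi^n\psi'^{-n}$ is pseudo-Anosov for all large $n$, see \cite{FM02}.
\end{itemize}

\section{Proof of the main results}\label{sec:proof}

Let $(M,g)$ and $\kappa$ be as in Theorem \ref{thm:main}. We begin with the domains whose boundary has no component of higher genus.

\begin{lemma}\label{lem:top}
If every boundary component of a domain $\Omega\subset M$ is a sphere or a torus, then
\[
|\partial\Omega|\ge2\kappa\min\{|\Omega|,V-|\Omega|\}.
\]
\end{lemma}

\begin{proof}
Call a connected domain \emph{elementary} if the image of its fundamental group in $\pi_1(M)$ is trivial or infinite cyclic. An elementary domain $E$ satisfies $|\partial E|\ge2\kappa|E|$. Indeed, if the image is trivial then $E$ lifts to $\widetilde M$. Otherwise a component of its preimage in $\widetilde M$ is an infinite cyclic cover of $E$. The union of $n$ consecutive fundamental domains in this cover has volume $n|E|$ and perimeter $n|\partial E|+O(1)$, and we let $n\to\infty$.

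As $M$ admits negative curvature, it is irreducible, and $\pi_1(M)$ is torsion-free and contains no $\mathbb Z^2$. So an embedded sphere bounds a ball. An embedded torus is compressible, and therefore bounds a solid torus or lies in a ball, see \cite{Hat}. In all cases, each component $T$ of $\partial\Omega$ separates $M$ and bounds an elementary domain $E_T$.

Any two components of $M\setminus\partial\Omega$ lie on opposite sides of some $T$, so one of them is contained in $E_T$. Hence at most one component of $M\setminus\partial\Omega$ has nonelementary closure. It follows that either all components of $\Omega$, or all components of $\overline{M\setminus\Omega}$, are elementary. We conclude by summing over these components.
\end{proof}

\begin{proposition}\label{prop:iso}
Every domain $\Omega\subset M$ with $0<|\Omega|\le V/2$ satisfies
\begin{equation}\label{eq:iso}
\frac1{|\partial\Omega|}\le\frac1A+\frac1{2\kappa|\Omega|}.
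\end{equation}
\end{proposition}

\noindent\textit{Idea of the proof.} Given a counterexample, we minimise the boundary area minus a function $J$ of the volume. The graph of $J$ is a tent with a rounded top, placed just above the counterexample. The slope of the tent is small enough for Lemma \ref{lem:top} to force a boundary component of genus at least two on the minimiser. The top is flat enough for Lemma \ref{lem:gauss} to make this component unstable.

\begin{proof}[Proof of Proposition \ref{prop:iso}]
Let $\Omega_0$ be a domain of volume $v_0\in(0,V/2]$, and define $P\in(0,A)$ by $1/P=1/A+1/(2\kappa v_0)$. Equivalently,
\begin{equation}\label{eq:P}
2\kappa v_0=P+\frac{P^2}{A-P}.
\end{equation}
Suppose that $|\partial\Omega_0|<P$. Put
\[
\Lambda=\frac{m(A-P)}{P^2},\qquad
q(s)=\begin{cases}
\Lambda s^2/2&\text{if }|s|\le2\kappa/\Lambda,\\
2\kappa|s|-2\kappa^2/\Lambda&\text{if }|s|\ge2\kappa/\Lambda,
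\end{cases}
\]
and $J(v)=P-q(v-v_0)$. The function $J$ is $C^1$, it satisfies $J\le P$ and $|J'|\le2\kappa$, and $J'$ is $\Lambda$-Lipschitz. We have $q(s)\ge2\kappa|s|-2\kappa^2/\Lambda$ for all $s$. Since $2\kappa^2\le m$, equation \eqref{eq:P} gives
\[
q(V-v_0)\ge q(v_0)\ge2\kappa v_0-\frac{2\kappa^2}{m}\,\frac{P^2}{A-P}\ge P .
\]
Thus $J(0)\le0$ and $J(V)\le0$. Consequently
\begin{equation}\label{eq:J}
J(v)\le\min\{P,\ 2\kappa v,\ 2\kappa(V-v)\},\qquad0\le v\le V.
\end{equation}

Let $\Omega$ minimise
\[
F(\Omega)=|\partial\Omega|-J(|\Omega|)
\]
among the sets of finite perimeter in $M$, and write $v=|\Omega|$. As $F(\Omega_0)<0$, we have
\begin{equation}\label{eq:neg}
|\partial\Omega|<J(v).
\end{equation}
By \eqref{eq:J} this implies $0<v<V$. The set $\Omega$ minimises perimeter for its volume, so it is a domain whose boundary has constant mean curvature $H$. By \eqref{eq:J}, \eqref{eq:neg} and Lemma \ref{lem:top}, some component $\Sigma$ of $\partial\Omega$ is neither a sphere nor a torus. It is orientable, so it has genus at least two. Its area $a$ is less than $P$.

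Move $\Sigma$ as in \eqref{eq:variation}, and set
\[
\Phi(t)=p_t-J(v)-J'(v)(v_t-v)+\tfrac\Lambda2(v_t-v)^2 .
\]
This function is smooth. Because $J'$ is $\Lambda$-Lipschitz,
\[
\Phi(t)\ge p_t-J(v_t)\ge F(\Omega)=\Phi(0).
\]
From $\Phi'(0)=0$ we get $H=J'(v)$. Then \eqref{eq:variation} and Lemma \ref{lem:gauss} give
\begin{align*}
0\le\Phi''(0)&=\Lambda a^2-\int_\Sigma\big(\Ric(\nu,\nu)+|\II|^2\big)\\
&\le\Lambda a^2-m(A-a)<\Lambda P^2-m(A-P)=0,
\end{align*}
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Multiplying \eqref{eq:iso} by $|\Omega|\le V/2$ gives the bound on $h(M)$.

Let $u$ be a Morse function on $M$. After subtracting a constant we may assume that $\{u>0\}$ and $\{u<0\}$ both have volume $V/2$. By Proposition \ref{prop:iso}, Lemma \ref{lem:rearr} applies to $u$ and to $-u$ with $\alpha=1/A$, $\beta=1/(2\kappa)$ and $L=V/2$. Adding the squares of the two inequalities, we find
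\[
\inf_{c\in\R}\|u-c\|\le\|u\|\le\Big(\frac V{\pi A}+\frac1\kappa\Big)\|\nabla u\| .
\]
Morse functions are dense in $H^1(M)$, so the bound on $\lambda_1(M)$ follows.
\end{proof}

We turn to the examples. The next proposition provides the long, negatively curved necks.

\begin{proposition}\label{prop:neck}
Let $g_t$, $t\in\R$, be a horizontal lift of the axis of a pseudo-Anosov class, and let $w$ be as in Lemma \ref{lem:wp}. There are $c,C>0$ such that, for all small $\eps>0$, the metric
\[
G_\eps=\eps^{-2}(1+\eps^2w)^2\,\mathrm dt^2+g_t
\]
on $S\times\R$ satisfies
\[
-1-C\eps^2\le K\le-c\eps^2,\qquad\Ric\ge-1-C\eps^2,\qquad\scal\ge-2-C\eps^2 .
\]
\end{proposition}

\begin{proof}
By uniqueness of horizontal lifts, the family $(g_t,B_t,w_t)$ is periodic in $t$ up to a fixed diffeomorphism of $S$. So $w$ is bounded below by a positive constant, and all error terms below are uniform on $S\times\R$.

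Put $\rho=1+\eps^2w$. The slices $S\times\{t\}$ have unit normal $\nu=\eps\rho^{-1}\partial_t$ and shape operator $\II=\eps\rho^{-1}B$. By the Gauss equation, their tangent planes have sectional curvature
\[
-1-\det\II=-1+O(\eps^2).
\]
By the Codazzi equation, the components of the curvature tensor with exactly one normal entry are given by the antisymmetrised derivative of $\II$. Since $\nabla B$ is totally symmetric, only the derivative of $\rho^{-1}$ contributes, and these components are $O(\eps^3)$. The Riccati equation and Lemma \ref{lem:wp} give
\begin{align*}
R(\cdot,\nu)\nu&=-\eps\rho^{-1}\partial_t\II-\II^2-\rho^{-1}\nabla^2\rho\\
&=-\eps^2\big(\dot B+B^2+\nabla^2w\big)+O(\eps^4)=-\eps^2w\,\Id+O(\eps^4).
\end{align*}

Let $e_1,e_2$ be an orthonormal frame of a slice. Every plane is represented by a unit bivector $x\,e_1\wedge e_2+Y\wedge\nu$, where $Y$ is tangent to the slice and $x^2+|Y|^2=1$. Its sectional curvature is
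\[
-\big(1+O(\eps^2)\big)x^2-\eps^2w|Y|^2+O(\eps^3).
\]
This proves the bounds on $K$. The curvature tensor differs from that of $\mathbb H^2\times\R$ by $O(\eps^2)$, which proves the other two bounds.
\end{proof}

Closing such a neck into a mapping torus would lose a factor of four in $\lambda_1V^2$, as the manifold would resemble a circle rather than an interval. We therefore fold the neck at both ends.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
\textbf{Step 1. Two involutions.}
Let $S$ be the orientation cover of a closed nonorientable hyperbolic surface of Euler characteristic $-1$. It has genus two, and the deck transformation $\sigma$ is an orientation-reversing involution without fixed points. A two-sided simple closed geodesic of $S/\sigma$ lifts to two distinct geodesics $\gamma$ and $\sigma\gamma$. Hence $\gamma$ has a neighbourhood $U$ in $\mathcal{PML}$ with $U\cap\sigma U=\emptyset$.

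Conjugating any pseudo-Anosov class by a high power of the Dehn twist about $\gamma$, we obtain a pseudo-Anosov class $\psi$ with both fixed points in $U$. Those of $\sigma\psi\sigma$ lie in $\sigma U$. By (b), for large $n$ the class
\[
\varphi=\psi^n\,\sigma\psi^{-n}\sigma=\sigma'\sigma,\qquad\text{where }\sigma'=\psi^n\sigma\psi^{-n},
\]
is pseudo-Anosov. The group $D=\langle\sigma,\varphi\rangle$ of mapping classes is infinite dihedral. Each of its elements outside $\langle\varphi\rangle$ is conjugate to $\sigma$ or to $\sigma'$, and so is represented by an orientation-reversing involution without fixed points.

\smallskip\noindent\textbf{Step 2. The manifolds.}
Since $\sigma\varphi\sigma=\varphi^{-1}$, the uniqueness in (a) shows that $D$ preserves the axis of $\varphi$. Parametrise the axis so that $\sigma$ acts by $t\mapsto-t$ and $\varphi$ by $t\mapsto t+T$ with $T>0$. Let $g_t$ be a horizontal lift.

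Each class $\tau\in D$ contains a unique diffeomorphism $f_\tau$ with $(f_\tau)_*g_0=g_{\tau(0)}$. By uniqueness of horizontal lifts, $(f_\tau)_*g_t=g_{\tau(t)}$ for all $t$, and it follows that $f_{\tau\tau'}=f_\tau f_{\tau'}$. Thus $D$ acts on $S\times\R$ by $(x,t)\mapsto(f_\tau(x),\tau(t))$. The action is proper and cocompact, and it preserves the orientation. It also preserves $|B|^2$, hence $w$, hence $G_\eps$.

The action is free. To see this, it suffices to consider $\tau\notin\langle\varphi\rangle$, for which $f_\tau$ is an involution. The lifts of $\mathrm{id}$ and $f_\tau$ to the universal cover of $S$ form a group, isomorphic to the preimage of $\langle\tau\rangle\subset\mathrm{Out}(\pi_1S)$ in $\mathrm{Aut}(\pi_1S)$. This group depends only on the class $\tau$, so it is torsion-free by Step 1. A fixed point of $f_\tau$ would give an element of order two in it.

We conclude that
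\[
M_k=(S\times\R,G_\eps)/\langle\sigma,\varphi^k\rangle
\]
is a closed orientable manifold, and a Riemannian cover of $M_1$ of degree $k$.

\smallskip\noindent\textbf{Step 3. The estimates.}
The coordinate $t$ induces a map from $M_k$ onto $[0,L]$, where $L=kT/2$. The metric $G_\eps$ is $(1+O(\eps^2))$-bi-Lipschitz to $\eps^{-2}\mathrm dt^2+g_t$, uniformly in $k$. For the latter metric, every slice $S\times\{t\}$ has area $4\pi$ and $M_k$ has volume $4\pi L/\eps$. The function $\cos(\pi t/L)$ descends to $M_k$, has mean zero, and has Rayleigh quotient $\eps^2\pi^2/L^2$. The slice $t=L/2$ bisects the volume. Hence, for $G_\eps$,
\begin{equation}\label{eq:examples}
\lambda_1(M_k)|M_k|^2\le16\pi^4+O(\eps^2),\qquad h(M_k)|M_k|\le8\pi+O(\eps^2),
\end{equation}
uniformly in $k$.

Multiplying the metric by $s>0$ multiplies $\lambda_1V^2$ by $s^2$ and $hV$ by $s$. By Proposition \ref{prop:neck}, we obtain $\scal\ge-6$ with $s=\frac13+O(\eps^2)$, and $\Ric\ge-2$ with $s=\frac12+O(\eps^2)$. In both cases $s=A/(4\pi)+O(\eps^2)$, and the sectional curvature is negative. It remains to take $\eps$ small.
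\end{proof}

\begin{remark}\label{rem:sectional}
With $s=1+O(\eps^2)$ the examples satisfy $-1\le K<0$. So \eqref{eq:examples} gives the upper bound $16\pi^4$ stated in the introduction for this normalisation.

The manifold $M_1$ is Haken and atoroidal, so it also carries a hyperbolic metric by Thurston's hyperbolisation theorem. Lift this metric to all its covers. In the double cover $(S\times\R)/\langle\varphi\rangle$, the fibre is homotopic to an embedded minimal surface of genus two \cite{SY79,FHS83}. Its area is at most $4\pi$ by the Gauss equation. A lift of this surface to $S\times\R$ is compact and separates the two ends. For large $k$, a suitable translate of it embeds in $M_k$ and divides $M_k$ into two parts of volume $|M_k|/2+O(1)$. Thus $\limsup_kh(M_k)|M_k|\le8\pi$ for the hyperbolic metrics, and the constant $4\pi$ in Corollary \ref{cor:hyp} is within a factor of two of the best possible.
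\end{remark}

Finally, we treat noncompact hyperbolic manifolds.

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
For closed $M$, this is Theorem \ref{thm:main} with $\kappa=1$ and $A=2\pi$. If $M$ has cusps, Thurston's Dehn filling theorem \cite{Thu} provides closed orientable hyperbolic manifolds $M^{(i)}$ which converge geometrically to $M$, with $|M^{(i)}|\to V$. A function $u\in C_c^\infty(M)$ can be transplanted to $M^{(i)}$ for large $i$, by maps whose bi-Lipschitz constants tend to $1$. Passing to the limit in the inequality for $M^{(i)}$, we get
\[
\int_M|\nabla u|^2\ge\frac{4\pi^4}{(V+2\pi^2)^2}\bigg(\int_Mu^2-\frac1V\Big(\int_Mu\Big)^2\bigg).
\]
Since $C_c^\infty(M)$ is dense in $H^1(M)$, the corollary follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cc}]
Let $r$ be the distance to the convex core, and let $N_R=\{r\le R\}$, a compact set. Outside the core, $r$ is locally $C^{1,1}$ and $\dv\nabla r\ge2\tanh r$. Apply the divergence theorem to $\nabla r$ on $\Omega\setminus N_R$. For every bounded set $\Omega$ of finite perimeter and every $R>0$, this gives
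\begin{equation}\label{eq:cut}
|\partial(\Omega\cap N_R)|+2\tanh(R)\,|\Omega\setminus N_R|\le|\partial\Omega| .
\end{equation}

We claim that every nonempty domain $\Omega_0\subset N$ satisfies \eqref{eq:iso} with $A=2\pi$ and any $0<\kappa<1$. Suppose not, and define $P$, $J$ and $F$ as in the proof of Proposition \ref{prop:iso}. Then $J(v)\le\min\{P,2\kappa v\}$ for $v\ge0$. Choose $R$ with $\tanh R\ge\kappa$. Since $|J'|\le2\kappa$, inequality \eqref{eq:cut} shows that $F(\Omega\cap N_R)\le F(\Omega)$. Hence a minimiser $\Omega$ of $F$ among subsets of $N_R$ is a minimiser among all bounded sets. It is therefore a domain, and it satisfies \eqref{eq:neg}.

The manifold $N$ is irreducible and its fundamental group contains no $\mathbb Z^2$. As in Lemma \ref{lem:top}, each embedded sphere or torus $T$ bounds a compact elementary domain $E_T$. Suppose that $\partial\Omega$ consists of spheres and tori. Each component of $\Omega$ is separated by one of them from an unbounded component of $N\setminus\Omega$, so it lies in some $E_T$. As $h(\mathbb H^3)=2$, we get $|\partial\Omega|\ge2|\Omega|$, contrary to \eqref{eq:neg}. Thus $\partial\Omega$ has a component of genus at least two, and the second variation gives the same contradiction as before. This proves the claim.

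Now let $\Omega$ be any domain of volume $v>0$. Letting $\kappa\to1$ in the claim, and using \eqref{eq:cut} with $R=1$ and $2\tanh1>3/2$, we obtain
\[
\frac1{|\partial\Omega|}\le\frac1{2\pi}+\frac1{2v}\qquad\text{and}\qquad|\partial\Omega|\ge\frac32(v-W).
\]
Fix $\theta>1$. We use the first inequality for $v\le\theta W$ and the second for $v>\theta W$, and find
\[
\frac1{|\partial\Omega|}\le\frac1{2\pi}\mathbf 1_{\{v\le\theta W\}}+\frac{2\theta}{3(\theta-1)}\,\frac1v .
\]
Every nonnegative function in $H^1(N)$ is a limit of functions $u_+$ with $u$ smooth, $\{u\ge0\}$ compact, and only finitely many critical points in this set. Lemma \ref{lem:rearr} therefore gives
\[
\frac1{\sqrt{\lambda_0(N)}}\le\frac{\theta W}{\pi^2}+\frac{4\theta}{3(\theta-1)} .
\]
The minimum of the right-hand side over $\theta>1$ is $\big(\sqrt W/\pi+2/\sqrt3\big)^2$.
\end{proof}

\end{document}
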